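\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ts}{\theta^{*}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}

\title{\bf Statistical Inference for Estimating Equations\\ up to the Optimal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Estimating equations define a $d$-dimensional parameter without assuming a model for the data. In general, the usual Z-estimator gives valid normal inference from $n$ observations only when $d$ is below $n^{1/2}$. For smooth estimating functions, the jackknife extends the range to about $n^{2/3}$. How far any method can go has remained open. We show that the limit is $n^{1-1/s}$, where $s\ge2$ is the smoothness of the \emph{expected} estimating function. Given a crude pilot, which is available for strongly monotone equations, we construct an estimator whose linear contrasts are asymptotically normal with the sandwich variance whenever $d=o(n^{1-1/s})$. We prove that no estimator can do this at larger dimensions, even for strongly convex losses and Gaussian data. The estimator debiases each step of a stochastic approximation by polarization. It uses no derivatives and makes one pass through the data, and the estimating function may be discontinuous. For misspecified logistic regression, and for misspecified quantile regression with a smooth conditional density, it gives root-$n$ confidence intervals when $d\le n^{1-\epsilon}$ for any fixed $\epsilon>0$, without sparsity.
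\end{abstract}

\noindent{\it Keywords:} debiased inference, Z-estimation, minimax rate, polarization, quantile regression.

\section{Introduction}

Many statistical targets are roots of a population equation $\E\,h(Z,\ts)=0$. Regression coefficients, quantile fits, instrumental variable parameters and weighted treatment effects all have this form, and they remain well defined when the working model is wrong. In fixed dimension, the root of the empirical equation is asymptotically normal with the sandwich variance. The question of how quickly the dimension $d$ may grow with the sample size $n$ goes back to Huber (1973). General answers require $d^2/n\to0$, often with extra logarithms, and require more when $h$ is not smooth (Portnoy, 1988; He and Shao, 2000). The obstacle is a bias of order $d/n$, which overtakes the standard error at $d\asymp n^{1/2}$.

Debiasing can overcome this obstacle when there is structure to exploit. One-step corrections of the lasso rely on sparsity (Javanmard and Montanari, 2014; van de Geer et al., 2014). Exact corrections for $d\asymp n$ rely on a correctly specified model and a special design (El Karoui et al., 2013; Sur and Cand\`es, 2019). Without such structure, Cattaneo et al.\ (2019) treated two-step estimators with $d\asymp n^{1/2}$. Lin et al.\ (2024) showed that the jackknife gives normal inference for general smooth Z-estimators when $n\gtrsim d^{3/2}$. To our knowledge, that is the widest range known for general nonlinear equations. It leaves open whether the exponent $3/2$ is a limit of the problem or of the method, and it does not cover discontinuous $h$.

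There are two difficulties in going further. The higher-order bias of a Z-estimator depends on unknown joint moments of $h$ and its derivatives, and those derivatives need not exist. Moreover, removing the mean of a term of size $d/n$ is not enough, because its fluctuations must also be made smaller than $n^{-1/2}$.

We handle both difficulties without estimating any bias. We evaluate the empirical equation at averages of several independent preliminary estimates, and combine the values so that every nonlinear Taylor term becomes multilinear in independent errors. Each such term is then smaller than the first-order error by a factor $\sqrt{d/n}$. The preliminary estimates come from the same procedure run on smaller samples, and a contraction argument closes the recursion. The result is an error of order
\begin{equation}\label{eq:rate}
n^{-1/2}+(d/n)^{s/2}
\end{equation}
in every direction, where $s$ is the smoothness of $\theta\mapsto\E\,h(Z,\theta)$. A matching lower bound shows that the threshold for normal inference is exactly $d=o(n^{1-1/s})$. The exponents $1/2$ and $2/3$ above are the cases $s=2$ and $s=3$.

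The closest ideas come from the estimation of smooth functionals $f(\theta)$, where the rate \eqref{eq:rate} was found by Koltchinskii and Zhilova (2021); see also Koltchinskii (2022). Our lower bound adapts their bump construction. Evaluating Taylor terms at independent copies is the principle behind higher-order influence functions (Robins et al., 2008) and the estimators of Koltchinskii and Li (2023); Bonhomme et al.\ (2024) give a related higher-order orthogonalization. The functional estimation results use a model that can be simulated, or a base estimator that is already root-$n$ accurate in every direction. In our problem, constructing such a base estimator is the whole task. For least squares, where the target is an explicit function of two means, see Chang et al.\ (2023) and Chang and Kuchibhotla (2026). The latter reach $d$ within logarithmic factors of $n$, and we do not improve on that special case.

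Section~\ref{sec:pre} sets up the problem and reviews polar forms. Section~\ref{sec:main} presents the estimator and its theory, and Section~\ref{sec:lower} gives the lower bound. Section~\ref{sec:app} treats quantile and logistic regression, and Section~\ref{sec:disc} discusses limitations. All proofs are in the supplement that follows the references.

\section{The Preamble}\label{sec:pre}

We write $\|\cdot\|$ for the Euclidean norm of a vector and for the operator norm of a matrix or multilinear map. For a random vector $X$, put
\[
|X|_p=(\E\|X\|^p)^{1/p},\qquad [X]=\sup_{\|w\|=1}\big(\E\ip{w}{X}^2\big)^{1/2}.
\]
Both satisfy the triangle inequality. Also $[X]\le|X|_2$, and $[BX]\le\|B\|\,[X]$ for a fixed matrix $B$. The quantity $[X]$ includes both bias and variance. Throughout, $s\ge2$ is a fixed real number and $m=\lceil s\rceil-1$. Constants never depend on $n$ or $d$.

\subsection{Estimating equations}

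Let $Z_1,\dots,Z_n$ be independent copies of $Z\sim P$, and let $h(z,\theta)\in\R^d$ be a known measurable function of $z$ and $\theta\in\R^d$. Define
\[
H(\theta)=\E\,h(Z,\theta),\qquad \hat H_{\cI}(\theta)=\frac1{|\cI|}\sum_{i\in\cI}h(Z_i,\theta),
\]
where $\cI$ is a batch of indices. The target $\ts$ satisfies $H(\ts)=0$, and $J$ denotes the Jacobian of $H$ at $\ts$. We seek inference for $\ip{w}{\ts}$, where $w$ is a unit vector. Both $P$ and $h$ may change with $n$.

\subsection{Polar forms}

For a function $F$ and points $v=(v_1,\dots,v_m)$, let $\bar v_S$ be the average of the $v_i$ with $i\in S$, and set
\begin{equation}\label{eq:blossom}
\sB F(v)=\frac1{m!}\sum_{\emptyset\ne S\subseteq\{1,\dots,m\}}(-1)^{m-|S|}\,|S|^m\,F(\bar v_S).
\end{equation}
If $F$ is a polynomial of degree at most $m$, then $\sB F$ is its polar form, or blossom (Ramshaw, 1989). This is the symmetric function that is affine in each $v_i$ and equals $F$ on the diagonal. For $m=2$, formula \eqref{eq:blossom} reads $2F(\bar v)-\{F(v_1)+F(v_2)\}/2$, which is the half-sample jackknife.

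\section{Recursively Debiased Estimation via Polarization}\label{sec:main}

A correction step $u\mapsto u-A\hat H_{\cI}(u)$ leaves behind a term that is quadratic in $u-\ts$. We therefore replace the evaluation at $u$ by
\begin{equation}\label{eq:G}
\sG F(u;v)=\sum_{i=1}^m\sB F(v_1,\dots,v_{i-1},u,v_{i+1},\dots,v_m)-(m-1)\,\sB F(v),
\end{equation}
where $v_1,\dots,v_m$ are auxiliary estimates. The next proposition shows that $\sG$ preserves the linear part of $F$ at $u$, and that it never repeats an argument in a nonlinear term.

\begin{proposition}\label{prop:polar}
Write $e_0=u-\ts$ and $e_i=v_i-\ts$.
\begin{enumerate}
\item[(a)] $\sG F(u;v)=\sum_\ell a_\ell F(x_\ell)$, where the at most $(m+1)2^m$ points $x_\ell$ are convex combinations of $u,v_1,\dots,v_m$. The weights depend only on $m$ and sum to one.
\item[(b)] If $F(\ts+e)=Je$, then $\sG F(u;v)=Je_0$.
\item[(c)] Let $F(\ts+e)=T_k[e,\dots,e]$, with $T_k$ symmetric and $k$-linear and $2\le k\le m$. Then $\sG F(u;v)$ is a linear combination of terms $T_k[e_{i_1},\dots,e_{i_k}]$ with distinct indices in $\{0,\dots,m\}$. The absolute values of the coefficients sum to at most $2m-1$.
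\end{enumerate}
\end{proposition}

The procedure starts from a crude pilot $(\theta_0,A)$, consisting of a point and a $d\times d$ matrix computed from a reserved block of data. Let $\Pi$ be the projection onto the closed ball $\cB$ with center $\theta_0$ and radius $r$. One \emph{update} is
\begin{equation}\label{eq:update}
\mathcal U(u,v,\cI)=\Pi\big\{u-A\,\sG\hat H_{\cI}(u;v)\big\}.
\end{equation}
The radius $r$ and a splitting fraction $\lambda$ are small constants, fixed in \eqref{eq:tuning} below.

\medskip\noindent{\bf The recursive estimator $\cA(N)$ on $N\ge1$ observations.}
If $N<1/\lambda$, return $\theta_0$. Otherwise put $b=\lfloor\lambda N\rfloor$. On disjoint parts of the data, compute $U=\cA(N-(m+1)b)$ and $m$ copies $V_1,\dots,V_m$ of $\cA(b)$. Return $\mathcal U(U,V,\cI)$, where $\cI$ holds the remaining $b$ observations.

\medskip
This estimator will attain the rate \eqref{eq:rate}. To obtain the sandwich variance as well, we average iterates as in Polyak and Juditsky (1992).

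\medskip\noindent{\bf The averaged estimator $\hat\theta$.}
Put
\[
\beta=\Big(\frac{d}{n^{1-1/s}}\Big)^{1/2},\qquad T=\lceil\beta^{-1/3}\rceil,\qquad b=\Big\lfloor\frac n{T+m+2}\Big\rfloor,\qquad b'=\lfloor b/T\rfloor .
\]
Reserve $b$ observations for the pilot, and compute $U_0=\cA(b)$ from $b$ others. For $t=1,\dots,T$, compute $m$ copies $V^{(t)}=(V^{(t)}_1,\dots,V^{(t)}_m)$ of $\cA(b')$ from new observations. Then take a new batch $\cI_t$ of size $b$, and set $U_t=\mathcal U(U_{t-1},V^{(t)},\cI_t)$. Return $\hat\theta=T^{-1}\sum_{t=1}^TU_{t-1}$.

\medskip
Each observation enters at most one update, so the procedure needs at most $(m+1)2^mn$ evaluations of $h$ after the pilot. Our guarantees use the following assumptions, with constants $L\ge1$ and $\alpha\in(0,1]$.

\begin{assumption}\label{a:mom}
For $\|\theta-\ts\|\le1$ and $\|w\|=1$, we have $\E|\ip{w}{h(Z,\theta)}|^{2s}\le L^{2s}$.
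\end{assumption}

\begin{assumption}\label{a:smooth}
There are symmetric $k$-linear maps $T_k$ such that, for $\|e\|\le1$,
\[
H(\ts+e)=Je+\sum_{k=2}^mT_k[e,\dots,e]+\mathcal R(e),\qquad \|\mathcal R(e)\|\le L\|e\|^s .
\]
Moreover $\|J\|\le L$ and $\|T_k\|\le L$.
\end{assumption}

\begin{assumption}\label{a:cont}
For $\|\theta-\ts\|\le1$ and $\|w\|=1$, we have $\Var\ip{w}{h(Z,\theta)-h(Z,\ts)}\le L^2\|\theta-\ts\|^{2\alpha}$.
\end{assumption}

Assumption~\ref{a:mom} asks for finitely many moments of one-dimensional projections. Assumption~\ref{a:smooth} holds when $H$ has a bounded H\"older norm of order $s$. It concerns only the expectation $H$, and only at the point $\ts$. Assumption~\ref{a:cont} is mean-square continuity, which indicator functions typically satisfy with $\alpha=1/2$.

For a constant $q<1$, we say that the pilot is \emph{adequate} on the event
\[
\cE=\big\{\|\theta_0-\ts\|\le r/2,\ \ \|A\|\le L,\ \ \|I_d-AJ\|\le q\big\}.
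\]
Only constant accuracy is needed. If $\|J^{-1}\|<L/2$, any consistent $\theta_0$ will do, together with the inverse of a Jacobian estimate that is consistent in operator norm. For monotone equations, no Jacobian estimate is needed.

\begin{proposition}\label{prop:pilot}
Let $\Theta$ be a known closed convex set containing $\ts$, and let $\|J\|\le L$. Suppose that, for some $\mu>0$, all $e\in\R^d$ and all $\theta\in\Theta$,
\[
\ip{Je}{e}\ge\mu\|e\|^2,\qquad \ip{H(\theta)}{\theta-\ts}\ge\mu\|\theta-\ts\|^2,\qquad \E\|h(Z,\theta)\|^2\le L^2d .
\]
Take $A=(\mu/L^2)I_d$ and $q=(1-\mu^2/L^2)^{1/2}$. Let $\theta_0$ be the result of $N\ge2$ projected stochastic approximation steps with step sizes $1/(\mu t)$. Then $P(\cE^c)\le4L^2d/(\mu^2r^2N)$.
\end{proposition}

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{a:mom} and~\ref{a:smooth}, there are constants $\lambda,r,c,C>0$, depending only on $(s,L,q)$, for which the following hold.
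\begin{enumerate}
\item[(a)] For all $N$ and $d$, conditionally on any adequate pilot,
\[
|\cA(N)-\ts|_{2s}\le C\sqrt{d/N},\qquad [\cA(N)-\ts]\le C\big\{N^{-1/2}+(d/N)^{s/2}\big\}.
\]
\item[(b)] If Assumption~\ref{a:cont} also holds, $J$ is invertible and $\beta\le c$, then
\[
\sqrt n(\hat\theta-\ts)=-\frac1{\sqrt n}\sum_{i=1}^nJ^{-1}h(Z_i,\ts)+\Delta,\qquad [\Delta\,1_{\cE}]\le C\beta^{\alpha/6}.
\]
\end{enumerate}
\end{theorem}

Part (b) recovers the classical linear expansion as soon as $d=o(n^{1-1/s})$, with no logarithmic loss. The same vector $\hat\theta$ serves for every contrast $w$.

The proof rests on the gap between the two norms in part (a). An error $e$ has length $\sqrt{d/n}$, so $T_2[e,e]$ can be as large as $d/n$. For independent errors, however,
\[
\big[T_2[e_1,e_2]\big]\le L\,[e_1]\,|e_2|_2,
\]
which is a small multiple of the quantity $[e_1]$ that we are trying to bound. The update \eqref{eq:update} is therefore a contraction in $[\,\cdot\,]$, up to sampling noise and the Taylor remainder.

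Confidence intervals can be formed without estimating the sandwich matrix, using the group $t$-statistic of Ibragimov and M\"uller (2010). Fix $K\ge2$, and run the whole procedure on $K$ disjoint groups of $\lfloor n/K\rfloor$ observations. Let $\bar t$ and $S$ be the sample mean and standard deviation of the $K$ estimates of $\ip{w}{\ts}$.

\begin{corollary}\label{cor:ci}
Suppose that Assumptions~\ref{a:mom}--\ref{a:cont} hold, that $d=o(n^{1-1/s})$, and that each pilot is adequate with probability tending to one. Let $\|w\|=1$, and let $v=\Var\ip{w}{J^{-1}h(Z,\ts)}$ be bounded away from zero. Then
\[
\sqrt{n/v}\,\ip{w}{\hat\theta-\ts}\Rightarrow N(0,1).
\]
The interval $\bar t\pm t_{K-1,1-a/2}\,S/\sqrt K$ has coverage tending to $1-a$ and length $O_P(n^{-1/2})$.
\end{corollary}

Under the conditions of Proposition~\ref{prop:pilot}, the requirement on the pilot holds automatically, because $d/b\to0$.

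Nonlinear targets are covered too. Suppose that $\tau(\theta)$ is real valued and that $\tau-\tau(\ts)$ has an expansion as in Assumption~\ref{a:smooth}. Append the unknown $t$ and the equation $t-\tau(\theta)=0$. Use the pilot $(\theta_0,\tau(\theta_0))$ and the matrix $\operatorname{diag}\{A,(1-q^2)/(2L^2)\}$. The enlarged system satisfies our conditions with new constants (Section~\ref{s:cor}), and the influence function of $t$ is $-\nabla\tau(\ts)^\top J^{-1}h(Z,\ts)$.

\section{Optimality of the Dimension Threshold}\label{sec:lower}

The second term of \eqref{eq:rate} is unavoidable, even when $h$ is the gradient of a known, infinitely differentiable, strongly convex loss.

\begin{theorem}\label{thm:lower}
Let $2\le d\le n$. There are a strongly convex loss with gradient $h$, and Gaussian laws $P_1,\dots,P_M$, with the following properties. Under each $P_j$, Assumptions~\ref{a:mom}--\ref{a:cont} and the conditions of Proposition~\ref{prop:pilot} hold with constants depending only on $s$, and $J=\operatorname{Cov}h(Z,\ts)=I_d$. For every estimator $\hat t$ of the first coordinate $\ts_1$, there are an index $j$ and a sign $\sigma$ such that
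\[
P_j^n\big\{\sigma(\hat t-\ts_1)\le-c_s(d/n)^{s/2}\big\}\ge\tfrac12-e^{-d/5},
\]
where $c_s>0$ depends only on $s$.
\end{theorem}

The term $n^{-1/2}$ is already necessary for a Gaussian mean, so \eqref{eq:rate} is the minimax rate over this class of problems. Now suppose that $d/n^{1-1/s}$ does not tend to zero. Along a subsequence, $d\to\infty$ and $\sqrt n\,c_s(d/n)^{s/2}\ge c'>0$. If $\sqrt n(\hat t-\ts_1)$ were asymptotically standard normal uniformly over the class, the probability in Theorem~\ref{thm:lower} would be at most $\Phi(-c')+o(1)$. This contradicts the theorem, since $\Phi(-c')<1/2$. Hence \emph{uniform normal inference with the sandwich variance is possible if and only if $d=o(n^{1-1/s})$}.

\section{Analysis of misspecified quantile and logistic regressions}\label{sec:app}

Let $Z=(X,Y)$ with $X\in\R^d$. The quantile regression coefficient at level $\kappa$ and the logistic regression coefficient for $Y\in\{0,1\}$ are the roots associated with
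\[
h(Z,\theta)=X\big(1\{Y\le X^\top\theta\}-\kappa\big)\qquad\text{and}\qquad h(Z,\theta)=X\big\{\Lambda(X^\top\theta)-Y\big\},
\]
where $\Lambda$ is the logistic function. We assume neither that the conditional quantile is linear nor that the logistic model is correct.

\begin{corollary}\label{cor:app}
Suppose that, for a known constant $L_0\ge1$, we have $\|\ts\|\le L_0$, $J\succeq L_0^{-1}I_d$, and $\E|\ip{w}{X}|^{2s}\le L_0$ for all unit $w$. For quantile regression, suppose also that $y\mapsto P(Y\le y\mid X)$ has $m$ derivatives bounded by $L_0$, the last being $(s-m)$-H\"older with constant $L_0$. Then Assumptions~\ref{a:mom}--\ref{a:cont} and the conditions of Proposition~\ref{prop:pilot} hold. Consequently, Corollary~\ref{cor:ci} applies whenever $d=o(n^{1-1/s})$ and $v$ is bounded away from zero.
\end{corollary}

For logistic regression with a sub-Gaussian design, $s$ can be taken as large as we like, so $d\le n^{1-\epsilon}$ is allowed for every fixed $\epsilon>0$. The same holds for quantile regression if the conditional density has bounded derivatives of all orders. By comparison, the normal approximations of He and Shao (2000), Belloni et al.\ (2019) and He et al.\ (2023) for quantile regression all require $d$ to be below $n^{1/2}$.

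\section{Conclusions and Discussions}\label{sec:disc}

The largest dimension that permits normal inference for general estimating equations is determined by the smoothness of the population equation. Smoothness of the individual estimating functions is not needed, and the optimal range is reached with a linear number of function evaluations.

Several questions remain. The lower bound is a worst case over estimating functions, so a particular model may allow a larger dimension. Our constants grow quickly with $s$, and we do not prove that analytic equations allow $d$ within logarithmic factors of $n$. Finally, the tuning uses bounds on $L$ and $q$, and we have not studied finite-sample performance numerically.

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Belloni, A., Chernozhukov, V., Chetverikov, D. and Fern\'andez-Val, I. (2019). Conditional quantile processes based on series or many regressors. \emph{J. Econometrics}.

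Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem. Preprint.

Cattaneo, M., Jansson, M. and Ma, X. (2019). Two-step estimation and inference with possibly many included covariates. \emph{Rev. Econ. Stud.}

Chang, W. and Kuchibhotla, A. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. Preprint.

Chang, W., Kuchibhotla, A. and Rinaldo, A. (2023). Inference for projection parameters in linear regression: beyond $d=o(n^{1/2})$. Preprint.

El Karoui, N., Bean, D., Bickel, P., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci.}

He, X., Pan, X., Tan, K. M. and Zhou, W.-X. (2023). Smoothed quantile regression with large-scale inference. \emph{J. Econometrics}.

He, X. and Shao, Q.-M. (2000). On parameters of increasing dimensions. \emph{J. Multivariate Anal.}

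Huber, P. (1973). Robust regression: asymptotics, conjectures and Monte Carlo. \emph{Ann. Statist.}

Ibragimov, R. and M\"uller, U. (2010). $t$-statistic based correlation and heterogeneity robust inference. \emph{J. Bus. Econom. Statist.}

Javanmard, A. and Montanari, A. (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \emph{J. Mach. Learn. Res.}

Koltchinskii, V. (2022). Estimation of smooth functionals in high-dimensional models: bootstrap chains and Gaussian approximation. \emph{Ann. Statist.}

Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. Preprint.

Koltchinskii, V. and Zhilova, M. (2021). Efficient estimation of smooth functionals in Gaussian shift models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}

Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for Z-estimators. Preprint.

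Nemirovski, A., Juditsky, A., Lan, G. and Shapiro, A. (2009). Robust stochastic approximation approach to stochastic programming. \emph{SIAM J. Optim.}

Polyak, B. and Juditsky, A. (1992). Acceleration of stochastic approximation by averaging. \emph{SIAM J. Control Optim.}

Portnoy, S. (1988). Asymptotic behavior of likelihood methods for exponential families when the number of parameters tends to infinity. \emph{Ann. Statist.}

Ramshaw, L. (1989). Blossoms are polar forms. \emph{Comput. Aided Geom. Design}.

Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections}.

Sur, P. and Cand\`es, E. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proc. Natl. Acad. Sci.}

van de Geer, S., B\"uhlmann, P., Ritov, Y. and Dezeure, R. (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. \emph{Ann. Statist.}

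\endgroup

\appendix
\section*{Supplement}

\section{Proofs of Propositions~\ref{prop:polar} and~\ref{prop:pilot}}

\begin{proof}[Proof of Proposition~\ref{prop:polar}]
Let $F(\ts+e)=T_k[e,\dots,e]$ with $0\le k\le m$. The function $Q(t,e)=t^{m-k}T_k[e,\dots,e]$ on $\R\times\R^d$ is homogeneous of degree $m$, and
\[
|S|^mF(\bar v_S)=Q\Big(\sum_{i\in S}(1,e_i)\Big).
\]
By the polarization identity, $\sB F(v)$ is the symmetric $m$-linear form of $Q$ evaluated at $(1,e_1),\dots,(1,e_m)$. That is,
\begin{equation}\label{eq:polarid}
\sB F(v)=\binom mk^{-1}\sum_{1\le i_1<\dots<i_k\le m}T_k[e_{i_1},\dots,e_{i_k}].
\end{equation}
For $k=0$, this shows that $\sB$ preserves constants. So does $\sG$, and (a) follows from \eqref{eq:blossom} and \eqref{eq:G}. For $k=1$, it gives
\[
\sG F(u;v)=Je_0+\frac{m-1}m\sum_{i=1}^mJe_i-\frac{m-1}m\sum_{i=1}^mJe_i=Je_0,
\]
which is (b). For (c), apply \eqref{eq:polarid} to each of the $m+1$ terms of \eqref{eq:G}.
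\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pilot}]
With $\eta=\mu/L^2$, we have
\[
\|(I_d-\eta J)e\|^2\le(1-2\eta\mu+\eta^2L^2)\|e\|^2=q^2\|e\|^2 .
\]
Also $\|A\|\le1\le L$, because $\mu\le L$.

The rest is the standard argument of Nemirovski et al.\ (2009). Start at any point of $\Theta$, and let $\theta^{(t)}$ be the projection onto $\Theta$ of $\theta^{(t-1)}-h(Z_t,\theta^{(t-1)})/(\mu t)$. Put $G=L^2d/\mu^2$ and $g_t=\E\|\theta^{(t)}-\ts\|^2$. Expanding the square gives $g_t\le(1-2/t)g_{t-1}+G/t^2$. Thus $g_2\le G/4$, and by induction $g_t\le G/t$ for $t\ge2$. Markov's inequality finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We condition on an adequate pilot and put $p=2s$. Let $r\le1/2$. Every point of $\cB$ is then within $2r\le1$ of $\ts$, and $\cB$ contains the ball of radius $r/2$ around $\ts$.

\subsection{One update}

\begin{lemma}\label{lem:step}
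Let $U,V_1,\dots,V_m$ be independent random points of $\cB$, independent of a batch $\cI$ of size $b\ge1$. Let $e_0,e_1,\dots,e_m$ be their differences from $\ts$, and put
\[
R=\max_{0\le i\le m}|e_i|_p,\qquad D=\max_{0\le i\le m}[e_i].
\]
Let $e^+=\mathcal U(U,V,\cI)-\ts$ and $\xi=\sG(\hat H_{\cI}-H)(U;V)$. Then
\begin{equation}\label{eq:step1}
|e^+|_p\le q|e_0|_p+C_1rR+C_1\sqrt{d/b}.
\end{equation}
Moreover $e^+=(I_d-AJ)e_0-A\xi+\zeta$, where
\begin{equation}\label{eq:step2}
[A\xi]\le C_1b^{-1/2},\qquad [\zeta]\le C_1\min(r,R)\,D+C_r\big\{R^s+(d/b)^{s/2}\big\}.
\end{equation}
Here $C_1$ depends only on $(s,L)$, and $C_r$ only on $(s,L,r)$.
\end{lemma}

\begin{proof}
In this proof, $C$ depends only on $(s,L)$. Let $\varepsilon=\max_i\|e_i\|$, so that $\varepsilon\le2r\le1$ and $|\varepsilon|_p\le(m+1)R$. By Assumption~\ref{a:smooth} and Proposition~\ref{prop:polar},
\[
\sG H(U;V)=Je_0+W+E .
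\]
Here $W$ is the combination of multilinear terms from Proposition~\ref{prop:polar}(c), and $E=\sum_\ell a_\ell\mathcal R(x_\ell-\ts)$. The error before projection is therefore
\[
y=(I_d-AJ)e_0-A\xi-AW-AE .
\]

\emph{Sampling noise.} Given $(U,V)$, each $(\hat H_{\cI}-H)(x_\ell)$ is an average of $b$ independent centered vectors. By Assumption~\ref{a:mom} and the Marcinkiewicz--Zygmund inequality, its inner product with a fixed unit vector has conditional $L^p$ norm at most $Cb^{-1/2}$. Hence $[\xi]\le Cb^{-1/2}$. Applying Minkowski's inequality in $L^{p/2}$ to the sum of the $d$ squared coordinates gives $|\xi|_p\le C\sqrt{d/b}$.

\emph{Nonlinear terms.} Pointwise, $\|W\|\le C\varepsilon^2$ and $\|E\|\le C\varepsilon^s\le C\varepsilon^2$. Consequently
\[
|W|_p+|E|_p\le CrR,\qquad [E]\le C|\varepsilon|_{p}^s\le CR^s .
\]
Now fix a unit vector $w$ and distinct indices $i_1,\dots,i_k$ with $k\ge2$. We can write
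\[
\ip{w}{T_k[e_{i_1},\dots,e_{i_k}]}=\ip{g}{e_{i_1}},
\]
where $g$ is a function of $e_{i_2},\dots,e_{i_k}$ and $\|g\|\le L\|e_{i_2}\|$. Since $g$ is independent of $e_{i_1}$,
\[
\E\ip{g}{e_{i_1}}^2\le D^2\,\E\|g\|^2\le L^2D^2R^2 .
\]
Thus $[W]\le CRD\le2C\min(r,R)D$, where we used $R\le2r$.

\emph{Projection.} The bounds above give $|y|_p\le q|e_0|_p+CrR+C\sqrt{d/b}$. Since $\ts\in\cB$, we have $\|e^+\|\le\|y\|$, which proves \eqref{eq:step1}. Next, $e^+=y$ when $\|y\|\le r/2$, and $\|e^+-y\|\le\|y\|$ always. Therefore $\|e^+-y\|\le(2/r)^{s-1}\|y\|^s$, and
\[
[e^+-y]\le(2/r)^{s-1}|y|_p^s\le C_r\big\{R^s+(d/b)^{s/2}\big\}.
\]
Taking $\zeta=-AW-AE+(e^+-y)$ proves \eqref{eq:step2}.
\end{proof}

\subsection{Part (a)}

Let $\bar q=(1+q)/2$. Choose first $\lambda\le1/(2m+2)$, and then $r\le1/2$, so small that
\begin{equation}\label{eq:tuning}
q\,\{1-(m+1)\lambda\}^{-s/2}\le\bar q,\qquad C_1r\,(2/\lambda)^{s/2}\le\frac{1-\bar q}2 .
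\end{equation}
This is possible because $C_1$ does not depend on $r$. From now on, $C$ may depend on $(s,L,q)$. Put
\[
\rho(N)=\sqrt{d/N},\qquad \phi(N)=N^{-1/2}+(d/N)^{s/2}.
\]
Both functions are decreasing, and both satisfy $f(tN)\le t^{-s/2}f(N)$ for $0<t\le1$. We prove by strong induction on $N$ that
\[
|\cA(N)-\ts|_p\le K_1\rho(N),\qquad [\cA(N)-\ts]\le K_2\phi(N).
\]

If $N<1/\lambda$, both left sides are at most one, so it suffices that $K_1,K_2\ge\lambda^{-1/2}$. Let $N\ge1/\lambda$. The estimate $U$ uses at least $\{1-(m+1)\lambda\}N$ observations. Each of $U,V_1,\dots,V_m$ uses at least $\lambda N/2$ and fewer than $N$ observations, and $b\ge\lambda N/2$. These estimates use disjoint data, so Lemma~\ref{lem:step} applies. By \eqref{eq:step1} and \eqref{eq:tuning},
\[
|\cA(N)-\ts|_p\le\Big\{\bar qK_1+\frac{1-\bar q}2K_1+C\Big\}\rho(N).
\]
This is at most $K_1\rho(N)$ once $K_1\ge2C/(1-\bar q)$.

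With $K_1$ fixed, the quantity $R$ of the lemma satisfies $R^s\le C\phi(N)$. By \eqref{eq:step2} and \eqref{eq:tuning},
\[
[\cA(N)-\ts]\le\Big\{\bar qK_2+\frac{1-\bar q}2K_2+C\Big\}\phi(N),
\]
where $C$ does not depend on $K_2$. Taking $K_2$ large completes the induction. \qed

\subsection{Part (b)}

Write $\rho=\sqrt{d/n}$ and $\rho'=\sqrt{d/b'}$, and note that $\rho\le\beta$. For $\beta\le c$, we have $T\asymp\beta^{-1/3}$ and $n/T^2\gtrsim d\beta^{-4/3}$. Hence, for small $c$,
\[
b\asymp n/T,\qquad b'\asymp n/T^2,\qquad b\ge T,\qquad \rho'\asymp T\rho,\qquad\rho'\le1 .
\]
The procedure uses at most $2b+Tb+Tmb'\le n$ observations. At each step, $U_{t-1}$, the points $V^{(t)}_i$ and the batch $\cI_t$ are independent. Now write $e_t=U_t-\ts$. Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:rec}
e_t=(I_d-AJ)e_{t-1}-A\xi_t+\zeta_t,\qquad t=1,\dots,T .
\end{equation}

\emph{Size of the iterates.} By part (a) and \eqref{eq:step1},
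\[
|e_t|_p\le(q+C_1r)|e_{t-1}|_p+C\rho' .
\]
By \eqref{eq:tuning}, $q+C_1r\le(1+\bar q)/2<1$. Since $|e_0|_p\le C\rho'$, it follows that $|e_t|_p\le C\rho'$ for all $t$. In the same way, \eqref{eq:step2} gives $[e_t]\le(q+C_1r)[e_{t-1}]+C\phi(b')$, so $[e_t]\le C\phi(b')$ for all $t$. Substituting both bounds into \eqref{eq:step2}, and using $\rho'\le1$, we get
\[
[\zeta_t]\le C\delta,\qquad \delta=\rho'(b')^{-1/2}+(\rho')^s .
\]
Finally, $[e_0]\le C\phi(b)\le C(b^{-1/2}+\delta)$. A further use of \eqref{eq:rec} then shows that $[e_t]\le C(b^{-1/2}+\delta)$ for all $t$.

\emph{Averaging.} Summing \eqref{eq:rec} over $t$ yields
\begin{equation}\label{eq:avg}
\hat\theta-\ts=-J^{-1}\frac1T\sum_{t=1}^T\xi_t+(AJ)^{-1}\Big(\frac{e_0-e_T}T+\frac1T\sum_{t=1}^T\zeta_t\Big).
\end{equation}
We have $\|(AJ)^{-1}\|\le1/(1-q)$ and $\|J^{-1}\|\le L/(1-q)$. The last term of \eqref{eq:avg} therefore has $[\,\cdot\,]$ norm at most $C(T^{-1}b^{-1/2}+\delta)$.

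\emph{The leading term.} Since $\sum_\ell a_\ell=1$ and $H(\ts)=0$, we can write $\xi_t=\hat H_{\cI_t}(\ts)+\xi_t'$, where
\[
\xi'_t=\sum_\ell a_\ell\big\{(\hat H_{\cI_t}-H)(x_\ell)-(\hat H_{\cI_t}-H)(\ts)\big\}.
\]
Given all auxiliary estimates, $U_0$ and the earlier batches, $\xi_t'$ has mean zero. The $\xi'_t$ are thus martingale differences. By Assumption~\ref{a:cont} and the $L^p$ bounds above, $[\xi'_t]\le Cb^{-1/2}(\rho')^\alpha$. Hence
\[
\Big[\frac1T\sum_{t=1}^T\xi_t'\Big]\le C(Tb)^{-1/2}(\rho')^\alpha .
\]

All bounds so far hold for every adequate pilot, so they hold unconditionally after multiplication by $1_{\cE}$. Also, $T^{-1}\sum_t\hat H_{\cI_t}(\ts)$ is the average of $h(Z_i,\ts)$ over a fixed set of $Tb$ indices. Its difference from the average over all $n$ indices has mean zero. In any direction, that difference has variance at most
\[
L^2\Big(\frac1{Tb}-\frac1n\Big)\le\frac C{nT},
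\]
because $n-Tb\le(m+2)b+T+m+2\le Cb$.

Collecting terms, and using $\rho\le\beta$ and $\sqrt n\,\rho^s=\beta^s$, we obtain
\[
[\Delta1_{\cE}]\le C\big\{T^{-1/2}+(T\beta)^\alpha+T^2\beta+(T\beta)^s\big\}\le C\beta^{\alpha/6}. \tag*{\qed}
\]

\section{Proof of Theorem~\ref{thm:lower}}

\emph{The construction.} Let $u_1$ be the first coordinate vector, and put $R_0=\frac12\sqrt{d/n}$ and $\varrho=R_0/4$. In the ball of radius $R_0$ in $u_1^\perp$, take a maximal set $\vartheta_1,\dots,\vartheta_M$ of points at mutual distances at least $2\varrho$. The balls of radius $R_0/2$ around these points cover that ball, so $M\ge2^{d-1}$. Let $P_j=N(\vartheta_j,I_d)$.

Fix a smooth function $\chi$ that equals one on $[0,1/4]$ and zero on $[1/2,\infty)$, and put $\psi(x)=x_1\chi(\|x\|^2)$. By the chain rule, the operator norm of each derivative of $\psi$ is bounded independently of $d$. For signs $\sigma_j$ and a constant $c_0\le1/4$, define
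\[
g(\theta)=c_0\varrho^{s+1}\sum_{j=1}^M\sigma_j\,\psi\Big(\frac{\theta-\vartheta_j}\varrho\Big).
\]
The loss is $\frac12\|z-\theta\|^2-g(\theta)$, so $h(z,\theta)=\theta-z-\nabla g(\theta)$.

\emph{The assumptions.} The bumps have disjoint supports, so $\|D^kg\|\le c_0C_k\varrho^{s+1-k}$. Since $\varrho\le1$, the derivatives of $g$ up to order $m+1$ are bounded. Moreover,
\[
\|D^{m+1}g(x)-D^{m+1}g(y)\|\le C\min\big(\varrho^{s-m},\ \varrho^{s-m-1}\|x-y\|\big)\le C\|x-y\|^{s-m}.
\]
Taylor's theorem now gives Assumption~\ref{a:smooth}. Choose $c_0=c_0(s)$ so small that $\|D^2g\|\le1/2$. Then the loss is strongly convex, and $\frac12I_d\preceq DH\preceq\frac32I_d$ everywhere. The vector $h(Z,\theta)-H(\theta)$ is standard normal and does not depend on $\theta$, which gives Assumptions~\ref{a:mom} and~\ref{a:cont}.

On the ball of radius $\varrho/2$ around $\vartheta_j$, we have $\nabla g=c_0\varrho^s\sigma_ju_1$. Under $P_j$, the unique root is therefore
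\[
\ts=\vartheta_j+c_0\varrho^s\sigma_ju_1,
\]
and $J=I_d$. Since $\|\ts\|\le1$, the conditions of Proposition~\ref{prop:pilot} hold with $\mu=1/2$ and $\Theta$ the unit ball.

\emph{Choice of signs.} Let $P_0=N(0,I_d)$ and $f_j=dP_j^n/dP_0^n$. Then $\E_0f_j^2=e^{n\|\vartheta_j\|^2}\le e^{d/4}$. For independent uniform signs,
\[
\E_\sigma\E_0\Big(\frac1M\sum_{j=1}^M\sigma_jf_j\Big)^2\le\frac{e^{d/4}}M\le4e^{-2d/5}.
\]
We can therefore fix signs for which $\E_0|M^{-1}\sum_j\sigma_jf_j|\le2e^{-d/5}$. This fixes the loss before any estimator is chosen.

\emph{The bound.} Given $\hat t$, let $\hat\sigma=1$ if $\hat t\ge0$ and $\hat\sigma=-1$ otherwise. Then
\[
\frac1M\sum_{j=1}^MP_j^n(\hat\sigma\ne\sigma_j)=\frac12-\frac12\E_0\Big(\hat\sigma\,\frac1M\sum_{j=1}^M\sigma_jf_j\Big)\ge\frac12-e^{-d/5}.
\]
So some $j$ has $P_j^n(\hat\sigma\ne\sigma_j)\ge1/2-e^{-d/5}$. On the event $\hat\sigma\neq\sigma_j$, we have $\sigma_j\hat t\le0$, and hence $\sigma_j(\hat t-\ts_1)\le-c_0\varrho^s$. The theorem follows with $c_s=c_08^{-s}$. \qed

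\section{Proofs of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
Since $P(\cE)>0$ eventually, $J$ is invertible with $\|J^{-1}\|\le L/(1-q)$. By Assumption~\ref{a:mom}, the centered variable $\ip{w}{J^{-1}h(Z,\ts)}$ has a bounded fourth moment, so Lyapunov's central limit theorem applies. Theorem~\ref{thm:main}(b) gives $\ip{w}{\Delta}=o_P(1)$, which proves the first claim. After centering and scaling by $\sqrt{n/(Kv)}$, the $K$ group estimates converge jointly to independent standard normal variables. The claims about the interval follow by continuous mapping.
\end{proof}

\begin{proof}[Verification for nonlinear targets]
The added equation is deterministic, and it is bounded near the root. It has the required expansion, so Assumptions~\ref{a:mom}--\ref{a:cont} hold with a larger $L$. Also $|\tau(\theta_0)-\tau(\ts)|\le C\|\theta_0-\ts\|$.

Put $\eta=(1-q^2)/(2L^2)$. The new iteration matrix maps $(e,t)$ to
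\[
\big((I_d-AJ)e,\ (1-\eta)t+\eta\ip{\nabla\tau(\ts)}{e}\big).
\]
By convexity, the squared norm of this vector is at most $(q^2+\eta L^2)\|e\|^2+(1-\eta)t^2$. Both coefficients are less than one. The enlarged pilot is therefore adequate once $\|\theta_0-\ts\|$ is below a small constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
In both problems $|\ip{w}{h}|\le|\ip{w}{X}|$ for every $\theta$. This gives Assumption~\ref{a:mom} and the moment condition of Proposition~\ref{prop:pilot}. Also,
\[
H(\theta)=\E\{X\,F_X(X^\top\theta)\}-\text{(a constant vector)},
\]
where $F_X$ is the conditional distribution function of $Y$ for quantile regression, and $F_X=\Lambda$ for logistic regression. Taylor's theorem for $F_X$ gives the expansion of Assumption~\ref{a:smooth}, with
\[
\ip{w}{T_k[e_1,\dots,e_k]}=\frac1{k!}\E\Big\{F_X^{(k)}(X^\top\ts)\ip{w}{X}\prod_{i=1}^k\ip{e_i}{X}\Big\},
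\]
and with $|\ip{w}{\mathcal R(e)}|\le C\,\E\{|\ip{w}{X}|\,|\ip{e}{X}|^s\}$. The same formula with $k=1$ gives $J$. H\"older's inequality bounds these quantities as required, because $s+1\le2s$.

In both problems,
\[
\E\ip{w}{h(Z,\ts+e)-h(Z,\ts)}^2\le C\,\E\big\{\ip{w}{X}^2|\ip{e}{X}|\big\}\le C\|e\|,
\]
so Assumption~\ref{a:cont} holds with $\alpha=1/2$.

Finally, take $\Theta=\{\theta:\|\theta\|\le L_0\}$. By the expansion of $H$, there is a constant $c_1>0$ such that $\ip{H(\ts+e)}{e}\ge\|e\|^2/(2L_0)$ for $\|e\|\le c_1$. For each unit vector $u$, the map $t\mapsto\ip{H(\ts+tu)}{u}$ is nondecreasing, because $F_X$ is. Hence, for $c_1\le\|e\|\le2L_0$,
\[
\ip{H(\ts+e)}{e}\ge\frac{c_1\|e\|}{2L_0}\ge\frac{c_1\|e\|^2}{4L_0^2}.
\]
This verifies the remaining condition of Proposition~\ref{prop:pilot}.
\end{proof}

\end{document}
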